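\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hb}{\overline{\mathbb{H}}}
\newcommand{\e}{\epsilon}
\newcommand{\w}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\dy}{\partial_y}
\newcommand{\dz}{\partial_z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Uniqueness for the Hydrostatic Euler Equations]{Unconditional Uniqueness and Finite Time Breakdown for the Hydrostatic Euler Equations}
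\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we prove that smooth solutions of the planar and axisymmetric hydrostatic Euler equations are determined by their initial data. No convexity, spectral stability or analyticity is assumed, so the theorem covers the flows near which the equations are ill-posed. The proof gives a finite speed of propagation and applies to Benney's full system of moment equations. We deduce that the hydrostatic limit holds for all Euler flows that stay bounded in $H^s$, $s>7/2$. Finally, we show that shear flows are the only periodic solutions that keep their regularity and the local Rayleigh condition for all positive times.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{s:Intro}

When an ideal fluid fills a long and thin channel or pipe, its leading order motion is governed by the hydrostatic Euler equations, which are also the basic inviscid case of the primitive equations of the ocean and the atmosphere. The known Cauchy theory rests on one of two hypotheses. The first is the local Rayleigh condition, that is, strict convexity of the velocity profile. It yields local well-posedness \cite{Bre99,MW12} and the hydrostatic limit \cite{Gre99,Bre03,MW12}. Strain and Wong \cite{SW16} found the corresponding sign condition for axisymmetric flows and extended these results to pipes. The second hypothesis is analyticity \cite{KTVZ11}, and the two can be combined \cite{KMVW14}.

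Once both are dropped, perturbations of wave number $n$ may grow like $e^{c|n|t}$ \cite{Ren09}, the equations are ill-posed in Sobolev spaces \cite{HKN16}, and the hydrostatic limit may fail \cite{Gre99}. Weak solutions of the inviscid primitive equations are not unique \cite{CM17,BMT24}. Smooth solutions can blow up \cite{CINT15,Won15,SW16}, but the data in these works violate the Rayleigh condition. Under that condition, Ca\~nulef-Aguilar \cite{CA} proved finite time breakdown for a class of data, and found necessary conditions for global existence.

These results leave open whether one smooth datum can launch two smooth solutions, and which convex data launch global solutions. Our goals are:
\begin{enumerate}[(i)]
\item to prove uniqueness and finite speed of propagation for smooth solutions, with no hypothesis on the shape of the velocity profile (Theorem \ref{thm:Uniqueness});
\item to prove the same for Benney's moment equations, which contain the free surface problem and several kinetic models (Theorem \ref{thm:Benney});
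\item to show that the hydrostatic limit can fail only through the loss of uniform Sobolev bounds (Theorem \ref{thm:Limit});
\item to show that, under the sign condition, \emph{every} periodic solution other than a shear flow breaks down in finite time (Theorem \ref{thm:Breakdown}).
\end{enumerate}
As far as we know, all four statements are new. The first two are the main results.

The obstacle to uniqueness is that the difference of two solutions obeys no energy estimate. The usual substitutes are not available either. Holmgren's theorem is false for nonlinear analytic systems \cite{Met93}, although it holds for scalar first order equations \cite{Met85}. Carleman estimates of Calder\'on's type require control of the multiplicities of the characteristic speeds. Here there is a whole interval of real speeds, and nothing is assumed about the complex ones, which may collide with each other or with that interval.

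We avoid the characteristic speeds altogether. Fluid particles obey Newton's law $\ddot X=-\dx p(t,X)$, and we complexify their velocity. At large complex velocities, the integrability of the equations provides an explicit map that matches any two solutions with the same data. An approximation theorem and a contour integral then force the two real Newton flows to coincide.

Several ingredients come from other subjects. The generating function $\la$ below is classical in the theory of Benney's equations \cite{Ben73,Zak80,Gib81}, as are its conjugate $M$ \cite{TT95} and its relation to conformal maps \cite{GT99}. The approximation formula is that of Baouendi and Treves \cite{BT81}; their method underlies \cite{Met85}. Complexified velocities and holomorphic discs with totally real boundary appear in the work of LeBrun and Mason \cite{LM02}, and in the transport twistor spaces of Bohr, Monard and Paternain \cite{BP23,BMP24}. Our construction of first integrals is an analogue of the Pestov--Uhlmann formula and of holomorphic integrating factors \cite{PU04,SU11}. The proof of (iv) starts from E.~Hopf's Riccati argument, which was applied to Newton's equation in \cite{BP95}; the corresponding identity for the hydrostatic Euler equations appears in \cite{CA}.

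Section \ref{s:Results} contains the equations and the statements. We construct first integrals in Section \ref{s:Integrals} and prove uniqueness in Section \ref{s:Uniqueness}. The hydrostatic limit and the breakdown are treated in Sections \ref{s:Limit} and \ref{s:Breakdown}. Elementary and classical facts are collected in Appendices \ref{app:Generating} and \ref{app:Complex}.

As for notation, $\T:=\R/\mathbb Z$, and $\HH$ is the open upper half-plane. For $W=(W^1,W^2)\in\C^2$ we write $[W]^2:=(W^1)^2+(W^2)^2$, with no complex conjugation. An exponent $\alpha\in(0,1)$ is fixed throughout. In Sections \ref{s:Integrals} and \ref{s:Uniqueness}, the constants $C$ depend on $\alpha$ only.

\section{Formulation and Main Results}\label{s:Results}

We first put the channel and the pipe in a common form, and then state the theorems.

\subsection{Formulation}

Let $I$ be $\T$ or a compact interval. The hydrostatic Euler equations on $[0,T]\times I\times[0,1]$ are
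\begin{equation}\label{e:HE}
\left\{\begin{aligned}
\dt u+u\dx u+v\dy u&=-\dx p, & \dy p&=0,\\
\dx u+\dy v&=0, & v|_{y=0,1}&=0, \qquad \int_0^1u\,dy=0 .
\end{aligned}\right.
\end{equation}
The last condition fixes the flux. For periodic flows the flux is constant, and a Galilean transformation makes it zero. Averaging the first equation in $y$ gives
\begin{equation}\label{e:Pressure}
E:=-\dx p=\dx e,\qquad e(t,x):=\int_0^1u^2\,dy .
\end{equation}
As observed in \cite{SW16}, the axisymmetric hydrostatic Euler equations become \eqref{e:HE} in the variables $y:=r^2$, $u:=u^x$, $v:=2ru^r$. The sign condition $\frac1r\partial_r(\frac1r\partial_ru^x)>0$ of \cite{SW16} becomes the local Rayleigh condition
\begin{equation}\label{e:Sign}
\dy\w>0,\qquad \w:=\dy u .
\end{equation}
All our results therefore apply to both geometries.

In the same variables, the rescaled Euler equations in a domain of thickness $\e$ consist of the second line of \eqref{e:HE} and
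\begin{equation}\label{e:Euler}
(\dt+u\dx+v\dy)\big(\dy u-\e^2\vartheta(y)\dx v\big)=0,
\end{equation}
where $\vartheta=1$ for the channel, and $\vartheta=1/(4y)$ for axisymmetric flows without swirl in the pipe. For $\e=0$ this is the vorticity form of \eqref{e:HE}.

\begin{defn}[Regular Solution]
A solution of \eqref{e:HE} is \emph{regular} if $u$ and $v$ belong to $C^1([0,T]\times I\times[0,1])$ and $\sup_t\|\dx p(t)\|_{C^{2,\alpha}(I)}<\infty$.
\end{defn}

By \eqref{e:Pressure}, every $C^4$ solution is regular. So is every solution with $u\in C([0,T];H^s)$, $s>7/2$, for a suitable $\alpha$. Indeed, in that case $u\in C_tC^2$ and $e\in C_tC^{3,\alpha}$, so that $\dt u\in C_tC^1$ and $v\in C^1$. This includes the solutions of \cite{MW12,SW16}.

For a real function $E(t,x)$ and a complex variable $z$, let
\[
L_E:=\dt+z\dx+E\dz .
\]

\begin{defn}[Benney Pair]
A \emph{Benney pair of radius $R$} on $[0,T]\times I$ consists of a real continuous function $E$ with $\sup_t\|E(t)\|_{C^{2,\alpha}(I)}<\infty$, and a $C^1$ function $\la(t,x,z)$, defined for $|z|>R$, such that:
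\begin{enumerate}[(i)]
\item $\la$ is holomorphic in $z$, and real for real $z$;
\item $|\la-z|\le R$, and $\la-z\to0$ as $z\to\infty$;
\item $L_E\la=0$.
\end{enumerate}
\end{defn}

If we write $\la=z+\sum_{n\ge0}A_nz^{-n-1}$, then (iii) says that $E=-\dx A_0$ and that the $A_n$ solve Benney's moment equations \cite{Ben73}:
\begin{equation}\label{e:Benney}
\dt A_n+\dx A_{n+1}+nA_{n-1}\dx A_0=0,\qquad n=0,1,2,\dots
\end{equation}
By Lemma \ref{lem:Generating}, a regular solution of \eqref{e:HE} with $|u|\le U$ gives a Benney pair of radius $2U$, namely $E=-\dx p$ and
\begin{equation}\label{e:G}
\la:=\frac1G,\qquad G(t,x,z):=\int_0^1\frac{dy}{z-u(t,x,y)} .
\end{equation}

\subsection{Main Results}

For $I=[x_-,x_+]$ and $c>0$, set
\[
\Delta(c):=\{(t,x);\ 0\le t\le T,\ x_-+ct\le x\le x_+-ct\}.
\]

\begin{thm}[Unconditional Uniqueness for the Hydrostatic Euler Equations]\label{thm:Uniqueness}
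Let $(u_j,v_j,p_j)$, $j=1,2$, be regular solutions of \eqref{e:HE} with $u_1=u_2$ at $t=0$.
\begin{enumerate}[(i)]
\item If $I=\T$, then $(u_1,v_1,\dx p_1)=(u_2,v_2,\dx p_2)$ for all $t\in[0,T]$.
\item If $I=[x_-,x_+]$ and $|u_1|,|u_2|\le U$, then the same equality holds for $(t,x)\in\Delta(C_\alpha U)$, where $C_\alpha$ depends on $\alpha$ only.
\end{enumerate}
\end{thm}

\begin{rem}
\hfil
\begin{enumerate}[(i)]
\item (Consequences) The symmetry $(t,x,v)\mapsto(-t,-x,-v)$ gives backward uniqueness as well. A regular periodic solution can neither leave nor reach a shear flow in finite time, however unstable that flow is. Analytic solutions are unique among regular solutions. Symmetries of the data, such as the parity imposed in \cite{CINT15}, are inherited by every regular solution.
\item (Scope) The theorem makes no assertion about existence. Its proof uses the exact structure of \eqref{e:HE}, and does not cover stratified, forced or genuinely three-dimensional flows.
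\end{enumerate}
\end{rem}

We will deduce Theorem \ref{thm:Uniqueness} from the following statement.

\begin{thm}[Unconditional Uniqueness for Benney's Moment Equations]\label{thm:Benney}
Let $(E_1,\la_1)$ and $(E_2,\la_2)$ be Benney pairs of radius $R$ on $[0,T]\times[x_-,x_+]$, with $\la_1=\la_2$ at $t=0$. Then they coincide for $(t,x)\in\Delta(C_\alpha R)$, where $C_\alpha$ depends on $\alpha$ only.
\end{thm}

\begin{rem}[Other Models]
Theorem \ref{thm:Benney} covers all real solutions of \eqref{e:Benney} such that $\|A_n\|_{C^1}$ grows at most geometrically and $A_0(t)$ is bounded in $C^{3,\alpha}$. For long waves with a free surface $y=h(t,x)$, one takes $A_n=\int_0^hu^n\,dy$. For the one-dimensional Vlasov--Dirac--Benney equation, with either sign of the interaction and compact support in velocity, one takes $A_n=\pm\int\xi^nf\,d\xi$. Thus uniqueness for that equation does not need the stability conditions under which it was solved in \cite{BB13,HKR16}.
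\end{rem}

Uniqueness turns compactness into convergence, and gives the next result.

\begin{thm}[Hydrostatic Limit and Conditional Stability]\label{thm:Limit}
Let $s>7/2$ and $0\le\e_n\to0$. Let $u_n\in C([0,T];H^s(\T\times(0,1)))$ solve the rescaled Euler equations \eqref{e:Euler} with $\e=\e_n$. Assume that $u_n(0)\to u_0$ in $L^2$ and that
\[
\sup_n\sup_{[0,T]}\|u_n\|_{H^s}<\infty .
\]
Then \eqref{e:HE} has a unique regular solution $u$ on $[0,T]$ with datum $u_0$, and the whole sequence $u_n$ converges to $u$ in $C([0,T];H^{s'})$ for every $s'<s$.
\end{thm}

The case $\e_n=0$ says that, on bounded sets of $C([0,T];H^s)$, solutions of \eqref{e:HE} depend continuously on their data in these weaker norms.

We turn to global existence under the sign condition. Recall from \cite[Theorem 2.5]{MW12} and \cite{SW16} that a periodic datum with $\w_0\in H^4$ and $\min\dy\w_0>0$ launches a solution $\w\in C([0,T];H^4)$ satisfying \eqref{e:Sign}, where $T$ depends only on an upper bound for $\|\w_0\|_{H^4}+(\min\dy\w_0)^{-1}$.

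\begin{thm}[Finite Time Breakdown of All Non-shear Flows]\label{thm:Breakdown}
Let $u$ solve \eqref{e:HE} on $[0,\infty)\times\T\times[0,1]$, with $\w\in C([0,\infty);H^4)$ and $\dy\w>0$ everywhere. Then $u$ is independent of $t$ and $x$.

Consequently, for every periodic datum with $\w_0\in H^4$, $\min\dy\w_0>0$ and $\dx u_0\not\equiv0$, the maximal time $T^*$ of existence in this class is finite, and
\begin{equation}\label{e:Breakdown}
\lim_{t\to T^*}\Big(\|\w(t)\|_{H^4}+\frac1{\min\dy\w(t)}\Big)=\infty .
\end{equation}
\end{thm}

\begin{rem}[Nature of the Breakdown]
No bound uniform in time is assumed, and the same result holds for negative times. The theorem does not decide which term in \eqref{e:Breakdown} diverges. If a solution loses convexity but stays regular, then Theorem \ref{thm:Uniqueness} shows that its continuation is unique.
\end{rem}

\section{Holomorphic First Integrals}\label{s:Integrals}

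This section concerns Newton's equation with an arbitrary force. We call $E$ \emph{admissible} if it is real and continuous on $[0,T]\times\R$ and $\sup_t\|E(t)\|_{C^{2,\alpha}(\R)}\le1$. We assume $T\le T_0$, where $T_0\le1$ depends on $\alpha$ only and will be decreased finitely many times, and we set
\[
Q:=[0,T]\times[-8,8].
\]
Let $X(s;t,x,\xi)$ be the solution of $\partial_s^2X=E(s,X)$ that has position $x$ and velocity $\xi\in\R$ at time $s=t$. Let $\Phi_t(x,\xi)$ be its position and velocity at time $0$.

A \emph{first integral of $E$} is a function $h(t,x,z)$, defined for $z$ in a region of $\Hb$ and $C^1$ up to the boundary, such that $\partial_{\bar z}h=0$ and $L_Eh=0$. Equivalently, at every point,
\begin{equation}\label{e:Span}
dh\in\operatorname{span}_\C\{dx-z\,dt,\ dz-E\,dt\}.
\end{equation}
For real $z$, a first integral is constant along the trajectories of Newton's equation.

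\subsection{Construction}

When $E=0$, the components of $Z^\circ:=(x-tz,z)$ are first integrals. We now perturb them. Since $E$ is not analytic, this cannot be done by following complex trajectories.

\begin{prop}[Existence of First Integrals]\label{prop:Z}
For every admissible $E$ there is a map $Z:Q\times\Hb\to\C^2$ whose components are first integrals, and such that
\begin{equation}\label{e:Z}
|Z-Z^\circ|+|\dx(Z-Z^\circ)|+|\dz(Z-Z^\circ)|\le CT .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: rescaled trajectories.} For $s,t\in[0,T]$, let $\gamma(\theta)$ solve
\[
\gamma''=(t-s)^2E(t+\theta(s-t),\gamma),\qquad\gamma(0)=x,\quad\gamma'(0)=-\sigma,
\]
and set $Y(s,t,x,\sigma):=\gamma(1)$. Then $X(s;t,x,\xi)=Y(s,t,x,(t-s)\xi)$, and
\[
Y=x-\sigma+(t-s)^2\int_0^1(1-\theta)E(t+\theta(s-t),\gamma(\theta))\,d\theta .
\]
The last integral is continuous in all variables, and bounded by $C$ in $C^{2,\alpha}(\R^2_{x,\sigma})$. Hence, for small $T_0$, the equation $Y=\eta$ has the unique solution
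\begin{equation}\label{e:Sigma}
\sigma=x-\eta+(t-s)^2\Sigma(s,t,x,\eta),
\end{equation}
where $\Sigma$ is continuous and bounded by $C$ in $C^{2,\alpha}(\R^2_{x,\eta})$.

\emph{Step 2: a parametrix.} Let $\mathcal A$ be the Banach space of continuous functions $a:[0,T]\times\R\to\C$ that vanish for $|x|\ge9$ and satisfy $\|a\|:=\sup_t\|a(t)\|_{C^{1,\alpha}}<\infty$. For $a\in\mathcal A$ and $|x|\le9$, the functions
\[
a_\pm(s,t,x,\sigma):=a(s,Y(s,t,x,\pm\sigma))
\]
vanish for $|\sigma|\ge19$, and are bounded by $C\|a\|$ in $C^{1,\alpha}_{x,\sigma}$. By interpolation, $a_\pm$, $\dx a_\pm$ and $\partial_\sigma a_\pm$ are continuous functions of $(s,t,x)$ with values in $C^{\alpha/2}_\sigma$. Let $\mathcal C$ be the Cauchy integral in $\sigma$, as in Appendix \ref{app:Complex}, and define
\[
\psi_\pm(s,t,x,z):=(\mathcal Ca_\pm)(s,t,x,|t-s|z)\qquad\text{for }\pm(t-s)\ge0,\quad z\in\Hb .
\]
By (B1), the functions $\psi_\pm$, $\dx\psi_\pm$ and $\dz\psi_\pm$ are continuous and bounded by $C\|a\|$. At $s=t$ we have $a_\pm=a(t,x\mp\sigma)$, so the two principal values in (B1) cancel and
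\begin{equation}\label{e:Jump}
\psi_+(t,t,x,z)+\psi_-(t,t,x,z)=a(t,x).
\end{equation}

For $s\ne t$ and $z\in\HH$, the substitution $\sigma=|t-s|\xi$ gives
\[
\psi_\pm=\frac1{2\pi i}\int_\R\frac{F}{\xi-z}\,d\xi,\qquad F:=a(s,X(s;t,x,\xi)).
\]
Since $\dt F+\xi\dx F+E\partial_\xi F=0$, an integration by parts shows that $L_E\psi_\pm=-\frac1{2\pi i}\dx\int F\,d\xi$. By \eqref{e:Sigma},
\begin{align*}
\int F\,d\xi&=\frac1{|t-s|}\int a(s,\eta)\big(1-(t-s)^2\partial_\eta\Sigma\big)\,d\eta\\
&=\frac1{|t-s|}\int a(s,\eta)\,d\eta+|t-s|\int\partial_\eta a(s,\eta)\,\Sigma\,d\eta .
\end{align*}
The singular term does not depend on $x$. Therefore
\begin{equation}\label{e:Lpsi}
L_E\psi_\pm=-\frac{|t-s|}{2\pi i}\int\partial_\eta a(s,\eta)\,\dx\Sigma\,d\eta .
\end{equation}
In particular, $\dt\psi_\pm$ also extends continuously to $s=t$ and to real $z$. It follows that
\[
\mathcal Ka:=\int_0^t\psi_+\,ds-\int_t^T\psi_-\,ds
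\]
is $C^1$ on $Q\times\Hb$ and holomorphic in $z$, and that $\mathcal Ka$, $\dx\mathcal Ka$ and $\dz\mathcal Ka$ are bounded by $CT\|a\|$. By \eqref{e:Jump} and \eqref{e:Lpsi},
\[
L_E\mathcal Ka=a+\mathcal Ra,\qquad
\mathcal Ra(t,x):=-\frac1{2\pi i}\int_0^T(t-s)\int\partial_\eta a(s,\eta)\,\dx\Sigma\,d\eta\,ds .
\]
The error $\mathcal Ra$ is continuous and independent of $z$, and $\sup_t\|\mathcal Ra(t)\|_{C^{1,\alpha}}\le CT^2\|a\|$.

\emph{Step 3: conclusion.} Fix $\chi_0\in C_c^\infty(-9,9)$ equal to $1$ on $[-8,8]$. For small $T_0$, the operator $a\mapsto a+\chi_0\mathcal Ra$ is invertible on $\mathcal A$ by a Neumann series. Let $a^1$ and $a^2$ be the preimages of $\chi_0tE$ and $-\chi_0E$; their norms are at most $C$. Since $L_EZ^\circ=(-tE,E)$, the map $Z:=Z^\circ+(\mathcal Ka^1,\mathcal Ka^2)$ has the required properties.
\end{proof}

We will use the following elementary implication, valid for $W\in\C^2$ and $P\in\R^2$:
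\begin{equation}\label{e:Cone}
|W-P|\le\tfrac14|P|\quad\Longrightarrow\quad\Re[W]^2=|\Re W|^2-|\Im W|^2\ge\tfrac12|P|^2 .
\end{equation}
Together with \eqref{e:Z}, it gives, for small $T_0$,
\begin{equation}\label{e:Positive}
\Re\,[Z(t,P)-Z(t,P')]^2\ge\tfrac12|P-P'|^2\qquad\text{for all }P,P'\in[-8,8]\times\R .
\end{equation}

\subsection{Approximation by Entire Functions}

We will work on two contours in the $z$-plane. Let
\[
b(\xi):=\tfrac18\max\{1-\xi^2,0\}^2,\qquad z_\beta(\xi):=\xi+i\beta(\xi)\quad\text{for }\beta\in\{0,b\}.
\]
Then $b$ is $C^1$, $|b'|\le\frac15$ and $|z_b|\ge\frac18$. The next lemma is a version of the Baouendi--Treves formula \cite{BT81}. What matters for us is that the same approximating functions serve both contours.

\begin{lem}[Simultaneous Approximation]\label{lem:BT}
Let $Z$ be given by Proposition \ref{prop:Z}, and let $g\in C^1([-4,4]\times\Hb)$ be holomorphic in $z$. There are entire functions $g_\tau$ on $\C^2$, $\tau\ge1$, with the following property. Let $\beta\in\{0,b\}$, $t\in[0,T]$ and $\mathcal Z(s,x,\xi):=Z(s,x,z_\beta(\xi))$. If $h\in C^1([0,t]\times[-4,4]^2)$ satisfies
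\begin{equation}\label{e:Closed}
h(0,x,\xi)=g(x,z_\beta(\xi))\qquad\text{and}\qquad dh\wedge d\mathcal Z^1\wedge d\mathcal Z^2=0,
\end{equation}
then $g_\tau(\mathcal Z(t,P))\to h(t,P)$ as $\tau\to\infty$, pointwise and boundedly for $P\in[-1,1]^2$.
\end{lem}

\begin{proof}
Extend $\mathcal Z$ and $h$ continuously to $-1\le s\le0$ by
\[
\mathcal Z(s,x,\xi):=Z\big(0,x,\xi+i(1+s)\beta(\xi)\big),\qquad h(s,x,\xi):=g\big(x,\xi+i(1+s)\beta(\xi)\big).
\]
The $3$-form in \eqref{e:Closed} vanishes there too, because the differentials of $g$ and of $Z(0,\cdot)$ are combinations of $dx$ and $dz$. Fix $\chi\in C_c^\infty((-4,4)^2)$ equal to $1$ on $[-3,3]^2$. For $W\in\C^2$, set
\[
\Theta:=\frac\tau\pi\,e^{-\tau[W-\mathcal Z]^2}\,h\;d\mathcal Z^1\wedge d\mathcal Z^2,\qquad
\mathcal J_\tau(s,W):=\int_{\{s\}\times\R^2}\chi\Theta .
\]
The function $g_\tau:=\mathcal J_\tau(-1,\cdot)$ is entire, and it depends only on $Z$ and $g$.

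Now take $W=\mathcal Z(t,P)$ with $P\in[-1,1]^2$. We apply Stokes' theorem on $-1\le s\le0$ and on $0\le s\le t$. It holds for forms $f\,d\mathcal Z^1\wedge d\mathcal Z^2$ with $f,\mathcal Z\in C^1$, by mollification. Since $d(\chi\Theta)=d\chi\wedge\Theta$,
\[
\mathcal J_\tau(t,W)-g_\tau(W)=\int_{[-1,t]\times\R^2}d\chi\wedge\Theta .
\]
By \eqref{e:Z}, $|\Re\mathcal Z(s,P')-P'|\le CT$ and $|\Im\mathcal Z|\le\frac18+CT$. On the support of $d\chi$ we have $|P'-P|\ge2$, and hence $\Re[W-\mathcal Z(s,P')]^2\ge1$ for small $T_0$. The last integral is thus $O(\tau e^{-\tau})$, uniformly in $P$.

It remains to study $\mathcal J_\tau(t,W)$. The Jacobian matrix of $\mathcal Z(t,\cdot)$ differs from the identity by at most $\frac15+CT\le\frac14$ in operator norm. By \eqref{e:Cone},
\[
\big|e^{-\tau[W-\mathcal Z(t,P')]^2}\big|\le e^{-\tau|P'-P|^2/2}.
\]
So $\mathcal J_\tau(t,W)$ is uniformly bounded. Substituting $P'=P+\tau^{-1/2}\zeta$ and using dominated convergence, we obtain
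\[
\lim_{\tau\to\infty}\mathcal J_\tau(t,W)=h(t,P)\,\frac{\det A}\pi\int_{\R^2}e^{-[A\zeta]^2}d\zeta,\qquad A:=\nabla_P\mathcal Z(t,P).
\]
The factor multiplying $h(t,P)$ is holomorphic in $A$ on the ball $\|A-\mathrm{Id}\|<\frac12$, and equals $1$ for real $A$. Hence it equals $1$.
\end{proof}

\section{Uniqueness}\label{s:Uniqueness}

Here we prove Theorems \ref{thm:Uniqueness} and \ref{thm:Benney}. Both will be reduced in Subsection \ref{ss:Reduction} to the following normalized statement.

\begin{prop}[Local Uniqueness]\label{prop:Local}
There exist $\delta\in(0,\frac1{200}]$ and $T_0>0$, depending on $\alpha$ only, with the following property. Let $T\le T_0$, let $E_1,E_2$ be admissible, and let $(E_j,\la_j)$ be Benney pairs of radius $\delta$ on $Q$ with $\la_1=\la_2$ at $t=0$. Then the two pairs coincide on $[0,T/2]\times[-1,1]$.
\end{prop}

\subsection{Matching at Large Velocities}

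The next lemma is the step in which integrability is used. Let
\[
Q':=[0,T/2]\times[-4,4],\qquad\mathcal O:=\{z\in\Hb;\ |z|\ge\tfrac1{10}\}.
\]

\begin{lem}[Matching Map]\label{lem:Psi}
Under the hypotheses of Proposition \ref{prop:Local}, with $\delta$ small, there is a $C^1$ map
\[
\Psi:Q'\times\mathcal O\to Q\times\Hb,\qquad(t,x,z)\mapsto(t',x',z'),
\]
such that:
\begin{enumerate}[(i)]
\item $\Psi$ is the identity at $t=0$, and $z'$ is real when $z$ is real;
\item $|z|^3|t'-t|+|z|^2|x'-x|\le CT$ and $|z|\,|z'-z|\le C$;
\item if $h$ is a first integral of $E_2$ on $Q\times\Hb$, then $h\circ\Psi$ is a first integral of $E_1$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: a second first integral.} We consider one pair and omit the index $j$. Let $k(t,x,\La)$, $|\La|>4\delta$, be the inverse of $\la$ given by Lemma \ref{lem:Inverse}. It satisfies $|k-\La|\le4\delta^2/|\La|$, and hence $|k^2-\La^2|\le9\delta^2$. By Cauchy's formula on the circle $|\La|=\frac1{40}$,
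\[
k=\La+\sum_{n\ge1}B_n\La^{-n},\qquad\frac{k^2}2=\frac{\La^2}2+\sum_{n\ge0}F_n\La^{-n},\qquad|B_n|+|F_n|\le C\delta^2\,40^{-n},
\]
where $B_n$ and $F_n$ are real $C^1$ functions on $Q$. The equation $\dt k+k\dx k=E$ gives $\dt B_n+\dx F_n=0$ for $n\ge1$. Thus
\[
S_n(t,x):=\int_0^xB_n(0,\eta)\,d\eta-\int_0^tF_n(s,x)\,ds
\]
satisfies $\dx S_n=B_n$ and $\dt S_n=-F_n$. For $|\La|>\frac1{30}$, define
\[
M(t,x,\La):=x-t\La-\sum_{n\ge1}nS_n\La^{-n-1}.
\]
Then $\dx M=\partial_\La k$ and $\dt M=-k\,\partial_\La k$. Consequently $m(t,x,z):=M(t,x,\la(t,x,z))$ is a first integral of $E$ for $|z|\ge\frac1{20}$, and
\[
\dx m\,\dz\la-\dz m\,\dx\la=\partial_\La k\,\dz\la=1 .
\]
Therefore $d\la$ and $dm$ form a basis of the space in \eqref{e:Span}.

\emph{Step 2: a real decomposition of $M$.} The functions $c_n(\La):=\sum_{l=0}^n\La^{-l}\bar\La^{\,l-n}$ are real, and satisfy
\[
|c_n|\le(n+1)|\La|^{-n},\qquad\La^{-n-1}=c_{n+1}-\La|\La|^{-2}c_n .
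\]
Hence
\begin{equation}\label{e:M}
M=(x+N^x)-(t+N^t)\La,
\end{equation}
where $N^x:=-\sum nS_nc_{n+1}$ and $N^t:=-|\La|^{-2}\sum nS_nc_n$. These functions are real and $C^1$ on $Q\times\{|\La|>\frac1{30}\}$, including the real $\La$-axis. With $N:=(N^t,N^x)$ and $\delta$ small,
\begin{equation}\label{e:N}
|\nabla_{t,x}N|+|\La|\,|\nabla_{t,x}N^t|\le\kappa:=C\delta^2|\La|^{-2}\le\tfrac14 .
\end{equation}
Also $|\Im\La^{-n}|\le n|\La|^{-n-1}|\Im\La|$, so that $|\Im(k-\La)|\le C\delta^2|\Im\La|$. For small $\delta$, $\Im k$ therefore has the same sign as $\Im\La$.

\emph{Step 3: definition of $\Psi$.} Let $q=(t,x)\in Q'$, $z\in\mathcal O$ and $\La:=\la_1(q,z)$. Then $|\La-z|\le\delta$ and $z=k_1(q,\La)$. We determine $q'=(t',x')$ from
\begin{equation}\label{e:Match}
q'=q+N_1(q,\La)-N_2(q',\La).
\end{equation}
The disc $|q'-q|\le t$ lies in $Q$. Since the data agree, $N_1=N_2$ at $t=0$. On that disc, \eqref{e:N} then gives
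\[
|N_1(q,\La)-N_2(q',\La)|\le3\kappa t,\qquad|\La|\,|N_1^t(q,\La)-N_2^t(q',\La)|\le3\kappa t .
\]
So the right-hand side of \eqref{e:Match} is a contraction of the disc into itself. Let $q'$ be its fixed point, and put $z':=k_2(q',\La)$.

The map $q'\mapsto q'+N_2(q',\La)$ is injective on $Q$ and has an invertible differential, so $\Psi$ is $C^1$ by the implicit function theorem. By Step 2, $\Im z'$ has the same sign as $\Im z$. At $t=0$ we have $q'=q$ and $k_1=k_2$, which proves (i). Part (ii) follows from the last display and from $|z'-z|\le8\delta^2/|\La|$. Finally $|z'|\ge\frac1{20}$, and \eqref{e:M} and \eqref{e:Match} show that
\[
\la_2\circ\Psi=\la_1,\qquad m_2\circ\Psi=m_1 .
\]
If $h$ is a first integral of $E_2$, then $dh$ is a combination of $d\la_2$ and $dm_2$. Hence $d(h\circ\Psi)$ is a combination of $d\la_1$ and $dm_1$, which proves (iii).
\end{proof}

\subsection{The Contour Identity}

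We can now compare the two Newton flows. Identity \eqref{e:Identity} below takes the place of the energy estimate.

\begin{proof}[Proof of Proposition \ref{prop:Local}]
Let $Z_j$ and $\Phi^j_t$ be the maps associated with $E_j$ in Section \ref{s:Integrals}. We apply Lemma \ref{lem:BT} with $Z=Z_1$ to both components of $g:=Z_2(0,\cdot)$. This gives entire maps $g_\tau:\C^2\to\C^2$. There is a solution $h$ of \eqref{e:Closed} on each contour, for $0\le s\le T/2$:
\begin{enumerate}[(a)]
\item For $\beta=0$, take $h(s,x,\xi):=Z_2(0,\Phi^1_s(x,\xi))$. The trajectories involved stay in $[-8,8]$ when $T_0$ is small. Both $h$ and $Z_1$ are annihilated by the real vector field $\partial_s+\xi\dx+E_1\partial_\xi$, so the $3$-form vanishes.
\item For $\beta=b$, take $h(s,x,\xi):=(Z_2\circ\Psi)(s,x,z_b(\xi))$. The components of $Z_2\circ\Psi$ and of $Z_1$ are first integrals of $E_1$, so the $3$-form vanishes by \eqref{e:Span}.
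\end{enumerate}

Fix $(t,x)\in[0,T/2]\times[-1,1]$, and define
\begin{align*}
D_\tau(z)&:=g_\tau(Z_1(t,x,z))-Z_2(t,x,z),&&z\in\Hb,\\
D_{\rm in}(\xi)&:=Z_2(0,\Phi^1_t(x,\xi))-Z_2(0,\Phi^2_t(x,\xi)),&&\xi\in[-1,1],\\
D_{\rm out}(z)&:=Z_2(\Psi(t,x,z))-Z_2(t,x,z),&&z\in\mathcal O .
\end{align*}
Note that $Z_2(t,x,\xi)=Z_2(0,\Phi^2_t(x,\xi))$ for $\xi\in[-1,1]$. By Lemma \ref{lem:BT}, $D_\tau$ converges boundedly to $D_{\rm in}$ on $[-1,1]$, and to $D_{\rm out}$ on the arc $\Gamma:=z_b([-1,1])$. The function $[D_\tau]^2$ is holomorphic in $\HH$ and continuous on $\Hb$, so its integrals along these two paths are equal. In the limit,
\[
\int_{-1}^1[D_{\rm in}]^2\,d\xi=\int_\Gamma[D_{\rm out}]^2\,dz .
\]

By Lemma \ref{lem:Psi}(iii), $D_{\rm out}$ is holomorphic in the interior of $\mathcal O$. By \eqref{e:Z} and $L_{E_2}Z_2=0$, we have $|\dx Z_2|+|\dz Z_2|\le C$ and $|\dt Z_2|\le C(1+|z|)$. Lemma \ref{lem:Psi}(ii) then gives $|D_{\rm out}(z)|\le C/|z|$. Closing the contour by a large half-circle, we see that the integral of $[D_{\rm out}]^2$ along $z_b(\R)$ vanishes. Therefore
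\begin{equation}\label{e:Identity}
\int_{-1}^1[D_{\rm in}]^2\,d\xi+\int_{|\xi|>1}[D_{\rm out}]^2\,d\xi=0 .
\end{equation}

Both integrands have nonnegative real part. For the first, \eqref{e:Positive} gives
\[
\Re[D_{\rm in}]^2\ge\tfrac12|\Phi^1_t(x,\xi)-\Phi^2_t(x,\xi)|^2 .
\]
For the second, let $\xi$ be real with $|\xi|>1$, and write $\Psi(t,x,\xi)=(t',x',\xi')$. Then $\xi'$ is real. Follow the trajectory of $E_2$ through this point from time $t'$ to time $t$. It moves by at most $(|\xi'|+1)|t'-t|\le CT$, so it stays in $[-8,8]$. Since $Z_2$ is constant along it, $Z_2(\Psi(t,x,\xi))=Z_2(t,P)$ for some $P\in[-8,8]\times\R$. By \eqref{e:Positive}, $\Re[D_{\rm out}(\xi)]^2\ge0$.

Taking real parts in \eqref{e:Identity}, we conclude that $\Phi^1_t(x,\xi)=\Phi^2_t(x,\xi)$ for $|\xi|\le1$. For $\xi\in[\frac12,1]$ this gives
\[
\la_1(t,x,\xi)=\la_1(0,\Phi^1_t(x,\xi))=\la_2(0,\Phi^2_t(x,\xi))=\la_2(t,x,\xi).
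\]
By analytic continuation in $z$, we get $\la_1=\la_2$ on $[0,T/2]\times[-1,1]$. Subtracting the two equations $L_{E_j}\la_j=0$ then gives $E_1=E_2$ there.
\end{proof}

\subsection{Proof of the Uniqueness Theorems}\label{ss:Reduction}

\begin{proof}[Proof of Theorem \ref{thm:Benney}]
Let $V:=R/\delta$ and $\ell\in(0,1]$. The change of variables
\[
\tilde t=\frac{V(t-t_0)}\ell,\quad\tilde x=\frac{x-x_0}\ell,\quad\tilde z=\frac zV,\quad\tilde\la=\frac\la V,\quad\tilde E=\frac{\ell E}{V^2}
\]
turns a Benney pair of radius $R$ into one of radius $\delta$. The norm of $\tilde E_j$ in $C^{2,\alpha}([-8,8])$ is $O(\ell)$, uniformly in $(t_0,x_0)$. So $\tilde E_j$ has an admissible extension when $\ell$ is small.

Put $T_\ell:=\ell T_0/(2V)$. Suppose that the two pairs agree on an interval at a time $t_0\le T-2T_\ell$. By Proposition \ref{prop:Local}, they agree during $[t_0,t_0+T_\ell]$ on the interval obtained by removing a length $8\ell$ at each end. We iterate this step and let $\ell\to0$. By continuity, the pairs agree on $\Delta(c)$ with $c=8\ell/T_\ell=16R/(\delta T_0)$.
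\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Uniqueness}]
Part (i) follows from part (ii), applied to the periodic extensions on long intervals. In case (ii), Lemma \ref{lem:Generating} and Theorem \ref{thm:Benney} give $E_1=E_2=:E$ on $\Delta(c)$, with $c=CU$. We will show that $u_1=u_2$ over $\Delta(c+3U)$.

Let $(X_j,Y_j)(t;x_0,y_0)$ be the flow of $(u_j,v_j)$, and fix $(t,x)\in\Delta(c+3U)$ with $t>0$. Particles with $|x_0-x|\le2Ut$ stay over $\Delta(c)$ up to time $t$. For them, both $X_1$ and $X_2$ solve $\ddot X=E(t,X)$ with initial position $x_0$ and initial velocity $u_1(0,x_0,y_0)$. Hence $X_1=X_2=:X$.

There is $T_1>0$, depending only on $\sup|\dx u_1|$ and $\sup|\dx E_1|$, such that $\partial_{x_0}X\ge\frac12$ for $t\le T_1$. For such $t$, since $|X-x_0|\le Ut$, the set $\{(x_0,y_0);\ X(t;x_0,y_0)=x\}$ is a $C^1$ graph over $y_0\in[0,1]$. Both flows preserve area, so the Jacobian determinant of $(X,Y_1-Y_2)$ vanishes. Thus $Y_1-Y_2$ is constant on the graph, and it is zero at $y_0=0$. Along the graph, $Y_1=Y_2$ runs from $0$ to $1$ and $u_j(t,x,Y_j)=\dot X$. This proves $u_1(t,x,\cdot)=u_2(t,x,\cdot)$.

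We repeat the argument from the times $T_1,2T_1,\dots$, and recover $v$ from incompressibility.
\end{proof}

\section{The Hydrostatic Limit}\label{s:Limit}

With uniqueness at hand, Theorem \ref{thm:Limit} follows from a compactness argument.

\begin{proof}[Proof of Theorem \ref{thm:Limit}]
Since $v_n=-\int_0^y\dx u_n$, we have $|\vartheta\,\dx v_n|\le\|\dx^2u_n\|_{L^\infty}$, which is bounded. So the transported quantity in \eqref{e:Euler} is $\dy u_n+O(\e_n^2)$ in $L^\infty$. Writing \eqref{e:Euler} in divergence form, we get
\[
\|\dy u_n(t)-\dy u_n(t')\|_{H^{-1}}\le C(|t-t'|+\e_n^2),
\]
with $C$ independent of $n$. By the $H^s$ bound, the zero flux condition and interpolation, the sequence $u_n$ is equicontinuous with values in $H^{s'}$ for every $s'<s$. By the Arzel\`a--Ascoli theorem, it is relatively compact in $C([0,T];H^{s'})$.

Any limit point $u$ solves \eqref{e:Euler} with $\e=0$. This means that
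\[
u(t)-u_0+\int_0^t(u\dx u+v\dy u)\,dt'
\]
does not depend on $y$. It therefore equals its vertical average, which is $\int_0^t\dx e\,dt'$. So $u$ solves \eqref{e:HE} with $p=-e$. It is regular, because we may take $s'>7/2$. By Theorem \ref{thm:Uniqueness} there is only one limit point, and the whole sequence converges.
\end{proof}

\section{Finite Time Breakdown}\label{s:Breakdown}

Throughout this section, $u$ is a global solution as in Theorem \ref{thm:Breakdown}. We first show that $\la$ becomes independent of $x$ along a sequence of times. We then carry this information back to the initial time by conformal maps.

\subsection{A Family of Monotone Quantities}

The vorticity is transported and $u$ has zero vertical mean, so
\[
|u|,\ |\dy u|\le U:=\|\w_0\|_{L^\infty}\qquad\text{for all }t\ge0 .
\]
By the Sobolev embedding and the equations, $\dx u$, $\w$, $\dx\w$ and $\dy\w$ are $C^1$ in $(t,x,y)$. Let $D_t:=\dt+u\dx+v\dy$, and let
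\[
\mu:=\dx u-\w\,\frac{\dx\w}{\dy\w}
\]
be the derivative of $u$ along the level curves of $\w$. Differentiating the equations gives
\begin{gather*}
D_t\dy\w=\mu\,\dy\w,\qquad D_t\dx\w=-\dx u\,\dx\w-\dx v\,\dy\w,\\
D_t\dx u=-(\dx u)^2-\w\dx v+\dx E,
\end{gather*}
and hence the Riccati equation (compare \cite{CA})
\begin{equation}\label{e:Riccati}
D_t\mu=-\mu^2+\dx E .
\end{equation}

Let $\la$ be given by \eqref{e:G}, and let $k(t,x,\La)$, $|\La|>8U$, be its inverse from Lemma \ref{lem:Inverse}.

\begin{lem}[Integrability in Time]\label{lem:Integrable}
With $J:=[20U,40U]$, we have
\[
\int_0^\infty\int_J\int_\T|\dx k|^2\,dx\,d\La\,dt<\infty .
\]
\end{lem}

\begin{proof}
Fix $\La\in J$ and put $\rho:=\partial_\La k$. Since $|k-\La|\le2U$, we have $k>U$, and Cauchy's estimate gives $\rho\ge\frac12$. Differentiating $\dt k+k\dx k=E$, we find
\begin{equation}\label{e:kRiccati}
\dt\rho+\dx(k\rho)=0,\qquad(\dt+k\dx)\dx k=-(\dx k)^2+\dx E .
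\end{equation}
To cancel the terms $\dx E$ in \eqref{e:Riccati} and \eqref{e:kRiccati}, we construct a positive measure that is carried by the fluid and has $x$-marginal $(1-\rho)\,dx$.

The function $H:=1/(\la-\La)$ has negative imaginary part on $\HH$, and $zH\to1$ at infinity. By (B2),
\[
H=\int\frac{d\nu_{t,x}(\xi)}{z-\xi}
\]
for a probability measure $\nu_{t,x}$, known as an Aleksandrov--Clark measure of $\la$. The function $G$ is negative to the left of the range of $u(t,x,\cdot)$, and strictly decreasing to its right. So the only singularity of $H$ outside that range is a simple pole at $z=k$, with residue $\rho$. Thus $\nu_{t,x}=\rho\,\delta_k+\nu'_{t,x}$, where $\nu'_{t,x}\ge0$ has mass $1-\rho$ and is supported in the range of $u(t,x,\cdot)$.

Expand $L_EH=0$ in powers of $1/z$. This shows that the measure $d\nu_{t,x}(\xi)\,dx$ satisfies
\[
\dt\nu+\xi\dx\nu+E\partial_\xi\nu=0
\]
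when tested against polynomials in $\xi$. The supports are bounded, so the equation holds in the sense of distributions. The two parts of $\nu$ are separated, and therefore $\nu'_t:=d\nu'_{t,x}(\xi)\,dx$ solves the same equation. Since $E$ is Lipschitz in $x$, the measure $\nu'_t$ is the image of $\nu'_0$ under the Newton flow.

Choose a positive measure $\varpi_0$ on $\T\times[0,1]$ whose image under $(x,y)\mapsto(x,u_0(x,y))$ is $\nu'_0$. For instance, lift each $(x,\xi)$ to the smallest possible $y$. Let $\varpi_t$ be the image of $\varpi_0$ under the fluid flow. Fluid particles obey Newton's equation, so the image of $\varpi_t$ under $(x,y)\mapsto(x,u(t,x,y))$ is $\nu'_t$. In particular, its $x$-marginal is $(1-\rho)\,dx$.

Now define
\[
\mathcal E(t):=\int_\T\rho\,\dx k\,dx+\int\mu\,d\varpi_t .
\]
By \eqref{e:Riccati}, \eqref{e:kRiccati} and $\int_\T\dx E\,dx=0$,
\[
\mathcal E'=-\int_\T\rho\,(\dx k)^2\,dx-\int\mu^2\,d\varpi_t\le-\mathcal E^2,
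\]
where we used the Cauchy--Schwarz inequality and the fact that the total mass is $1$. If $\mathcal E$ were ever negative, it would reach $-\infty$ in finite time. Hence $\mathcal E\ge0$, and
\[
\frac12\int_0^\infty\int_\T|\dx k|^2\,dx\,dt\le\mathcal E(0)\le\sup_{\T\times J}|\dx k(0)|+\sup|\mu(0)| .
\]
It remains to integrate over $\La\in J$.
\end{proof}

\subsection{Rigidity of Global Solutions}

\begin{proof}[Proof of Theorem \ref{thm:Breakdown}]
\emph{Step 1: a limit profile.} By Lemma \ref{lem:Integrable}, there are times $t_n\to\infty$ such that $\int_J\int_\T|\dx k(t_n)|^2\,dx\,d\La\to0$. Hence
\begin{equation}\label{e:Flat}
\sup_{x\in\T}\|k(t_n,x,\cdot)-k(t_n,0,\cdot)\|_{L^2(J)}\to0 .
\end{equation}
The profiles are uniformly Lipschitz in $y$. So we may assume that $u(t_n,0,\cdot)$ converges uniformly to a convex function $u_\infty$ with zero mean. Let $\la_\infty$ and $e_\infty$ be associated with $u_\infty$ by \eqref{e:G} and \eqref{e:Pressure}.

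For any points $x_n$, every limit point of $u(t_n,x_n,\cdot)$ has the same function $k$ on $J$ as $u_\infty$, by \eqref{e:Flat}. By analytic continuation it has the same $\la$, and thus the same $e$. Consequently, uniformly in $x$,
\begin{equation}\label{e:Convergence}
\la(t_n,x,\cdot)\to\la_\infty\ \text{ locally uniformly on }\HH,\qquad e(t_n,x)\to e_\infty .
\end{equation}
The energy $\int_\T e\,dx$ is conserved, so
\begin{equation}\label{e:Energy}
\int_\T e(0,x)\,dx=e_\infty .
\end{equation}

\emph{Step 2: transport of boundary values.} By Lemma \ref{lem:Univalent}, $\la(t,x,\cdot)$ and $\la_\infty$ map $\HH$ conformally onto domains $\Omega_{t,x}$ and $\Omega_\infty$, and $|\la|\le|z|+8U$. For every $(t,x)$, the limit $\la^+(t,x,\xi):=\lim_{\eta\to0^+}\la(t,x,\xi+i\eta)$ exists for almost every $\xi$. Let $\varphi_0\in C^1_c(\T\times\R)$ and $\varphi(t):=\varphi_0\circ\Phi_t$. Since $L_E\la=0$,
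\[
\frac d{dt}\iint\la(t,x,\xi+i\eta)\,\varphi\,dx\,d\xi=i\eta\iint\la(t,x,\xi+i\eta)\,\dx\varphi\,dx\,d\xi .
\]
We integrate in time and let $\eta\to0^+$. As $\Phi_t$ preserves area, we obtain
\begin{equation}\label{e:Transport}
\la^+(t)=\la^+(0)\circ\Phi_t\qquad\text{almost everywhere on }\T\times\R .
\end{equation}

\emph{Step 3: the pressure is constant.} Let $K\subset\Omega_\infty$ be compact. By \eqref{e:Convergence} and Hurwitz's theorem, $K\subset\Omega_{t_n,x}$ for all $x$ when $n$ is large. Boundary values of a conformal map lie outside its image, so $\la^+(t_n)\notin K$ almost everywhere. By \eqref{e:Transport}, the same is true of $\la^+(0)$. Since $K$ is arbitrary, $\la^+(0)\notin\Omega_\infty$ almost everywhere.

By (B3), it follows that $\Omega_\infty\cap\partial\Omega_{0,x}=\emptyset$ for almost every $x$. The set $\Omega_\infty$ is connected, and it meets $\Omega_{0,x}$ because both contain all large points of $\HH$. Hence $\Omega_\infty\subset\Omega_{0,x}$. So $\phi:=\la(0,x,\cdot)^{-1}\circ\la_\infty$ maps $\HH$ into itself. By Lemma \ref{lem:Generating},
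\[
\phi(z)=z+\frac{e(0,x)-e_\infty}z+O(|z|^{-2})\qquad\text{as }z\to\infty .
\]
By (B2), $\Im\phi(i\eta)\ge\eta$, which forces $e(0,x)\le e_\infty$. Together with \eqref{e:Energy}, this shows that $e(0,\cdot)$ is constant. The argument can be started at any time, so $E=\dx e$ vanishes for all $t\ge0$.

\emph{Step 4: conclusion.} Now $D_t\mu=-\mu^2$ everywhere, and $D_t\dx u=-(\dx u)^2$ on the walls $y=0,1$. Since the solution is global, $\mu\ge0$ everywhere and $\dx u\ge0$ on the walls. By periodicity, $\dx u=0$ on the walls. Integrating the identity
\[
\mu\,\dy\w=\dy(\w\,\dx u)-\dx(\w^2)
\]
over $\T\times[0,1]$, we get $\mu\equiv0$. Thus $\dy(\dx u/\w)=0$ wherever $\w\ne0$. On each vertical segment $\w$ has at most one zero, so every component of $\{\w\ne0\}$ contains a point of a wall. Therefore $\dx u\equiv0$, and then $v\equiv0$ and $\dt u\equiv0$.

This proves the first assertion. The second follows from it and from the local existence theorem recalled before Theorem \ref{thm:Breakdown}.
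\end{proof}

\appendix

\section{Basic Properties of the Generating Function}\label{app:Generating}

This appendix proves the three elementary facts about $\la$ that were used above.

\begin{lem}[Generating Function]\label{lem:Generating}
Let $(u,v,p)$ be a regular solution with $|u|\le U$, and let $\la$ be given by \eqref{e:G}. For $z$ outside the range of $u(t,x,\cdot)$, we have $L_E\la=0$, and $\Im\la$ has the sign of $\Im z$. Moreover $(E,\la)$ is a Benney pair of radius $2U$, and $\la=z-e/z+O(|z|^{-2})$ at infinity.
\end{lem}

\begin{proof}
For any smooth $f$, equations \eqref{e:HE} give
\[
\dt\int_0^1f(u)\,dy+\dx\int_0^1uf(u)\,dy=E\int_0^1f'(u)\,dy .
\]
Take $f(u)=1/(z-u)$. Since $uf=zf-1$ and $f'=-\dz f$, we get $L_EG=0$. Outside the range of $u$, the function $G$ does not vanish and $\Im G$ has the sign of $-\Im z$. This proves the first assertion. For $|z|>2U$, the zero flux condition gives
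\[
zG-1=\frac1z\int_0^1\frac{u^2}{z-u}\,dy,\qquad|zG-1|\le\frac{2U^2}{|z|^2}\le\frac12 .
\]
Hence $|\la-z|\le4U^2/|z|\le2U$, and the expansion follows.
\end{proof}

\begin{lem}[Inverse Function]\label{lem:Inverse}
Let $(E,\la)$ be a Benney pair of radius $R$. For $|\La|>4R$, the equation $\la(t,x,k)=\La$ has a unique solution $k(t,x,\La)$ with $|k|>R$. This solution is $C^1$, holomorphic in $\La$ and real for real $\La$, and
\[
|k-\La|\le\frac{4R^2}{|\La|},\qquad\dt k+k\dx k=E .
\]
\end{lem}

\begin{proof}
Any solution lies in the disc $|z-\La|\le R$. On this disc $|\dz\la-1|\le\frac12$, by Cauchy's estimate. So $z\mapsto\La+z-\la(t,x,z)$ is a contraction of the disc into itself, and $k$ is its fixed point. The regularity follows from the implicit function theorem. The function $k-\La$ is bounded by $R$ and vanishes at infinity, so the Schwarz lemma gives the estimate. Differentiating $\la(t,x,k)=\La$ and using $L_E\la=0$ gives the equation.
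\end{proof}

\begin{lem}[Univalence for Convex Profiles]\label{lem:Univalent}
Let $u$ be continuous and convex on $[0,1]$, with zero mean and $|u|\le U$. Then $\la$ is injective on $\HH$, its image contains $\{\La\in\HH;\ |\La|>8U\}$, and $|\la(z)|\le|z|+8U$ on $\HH$.
\end{lem}

\begin{proof}
Let $u_-:=\min u$. The function $\xi\mapsto|\{y;\ u(y)\le\xi\}|$ is concave on $[u_-,\infty)$. So the distribution of $u$ is an average of uniform distributions on intervals $[u_-,\xi]$, with respect to a probability measure $d\varsigma(\xi)$. This is Khinchine's representation. It gives
\[
(z-u_-)\,G'(z)=-\int\frac{d\varsigma(\xi)}{z-\xi},
\]
which has positive imaginary part on $\HH$. The left-hand side is the derivative of $G$ with respect to $\log(z-u_-)$, a variable that ranges over a convex strip. Integrating along segments of the strip, as in the Noshiro--Warschawski theorem, we see that $G$ and $\la$ are injective.

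If $\La\in\HH$ and $|\La|>8U$, then $k(\La)\in\HH$ and $\la(k(\La))=\La$. So whenever $|\la(z)|>8U$, injectivity gives $z=k(\la(z))$, and then $|\la(z)-z|\le2U$.
\end{proof}

\section{Facts from Complex Analysis}\label{app:Complex}

We have used the following classical results; see \cite{Mus53}, \cite{Don74} and \cite{GM05} respectively.

\begin{enumerate}
\item[(B1)] (Plemelj--Privalov) Let $0<\theta<1$, and let $f\in C^\theta(\R)$ be supported in a fixed compact interval. Then $\mathcal Cf(z):=\frac1{2\pi i}\int\frac{f(\sigma)}{\sigma-z}\,d\sigma$ extends continuously from $\HH$ to $\Hb$, with $\sup|\mathcal Cf|\le C\|f\|_{C^\theta}$ and
\[
\mathcal Cf(0)=\frac12f(0)+\frac1{2\pi i}\,\mathrm{p.v.}\!\int\frac{f(\sigma)}\sigma\,d\sigma .
\]
If $f\in C^{1,\theta}$, then $(\mathcal Cf)'=\mathcal C(f')$.

\item[(B2)] (Nevanlinna) Let $H$ be holomorphic on $\HH$, with $\Im H\le0$ and $i\eta H(i\eta)\to1$ as $\eta\to\infty$. Then $H=\int\frac{d\nu(\xi)}{z-\xi}$ for a unique probability measure $\nu$. This measure vanishes on every open interval across which $H$ extends holomorphically with real values. If $\phi:\HH\to\HH$ is holomorphic and $\phi(i\eta)/(i\eta)\to1$, then $\Im\phi(z)\ge\Im z$.

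\item[(B3)] (Support of Harmonic Measure) Let $\la$ map $\HH$ conformally onto $\Omega$. If an open set meets $\partial\Omega$, then it has positive harmonic measure. That is, it contains $\la(\xi+i0)$ for all $\xi$ in a set of positive Lebesgue measure.
\end{enumerate}

\end{document}
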